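\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ai}{Ai}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Dirac cones and magic angles]{Dirac cones at infinitely many angles and the quantization of magic angles in twisted multilayer graphene}
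\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the chiral model of two twisted $n$-layer graphene stacks, Li and Yang showed that the bands at zero energy are flat, cross to order $n$, or contain Dirac cones. That the last case occurs was known only numerically. We prove that it occurs at infinitely many real twisting parameters, which lie asymptotically at zeros of a trigonometric polynomial. We also prove that there are infinitely many real magic parameters, and that the large ones are $(j+\frac12)\gamma+o(1)$, $j\in\mathbb N$, with $\gamma$ given by a Dirichlet problem on a triangle. This establishes the asymptotically equal spacing observed by Tarnopolsky, Kruchkov and Vishwanath for twisted bilayer graphene.
\end{abstract}

\maketitle

\section{Introduction}
We study the chiral model \cite{TKV} of two $n$-layer graphene stacks twisted against each other \cite{WL22,LVK}. Its Hamiltonian is
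\[
H(\alpha)=\begin{pmatrix}0&D_n(\alpha)^*\\ D_n(\alpha)&0\end{pmatrix},\qquad
D_n(\alpha)=\begin{pmatrix}D(\alpha)&t_1T_+&&\\ t_1T_-&D(0)&\ddots&\\ &\ddots&\ddots&t_{n-1}T_+\\ &&t_{n-1}T_-&D(0)\end{pmatrix},
\]
where $t_j\neq0$, $T_+=\diag(1,0)$, $T_-=\diag(0,1)$ and, with $\omega=e^{2\pi i/3}$ and $D_{\bar z}=\frac1i\partial_{\bar z}$,
\[
D(\alpha)=\begin{pmatrix}2D_{\bar z}&\alpha U(z)\\ \alpha U(-z)&2D_{\bar z}\end{pmatrix},\qquad
U(z)=\sum_{j=0}^2\omega^je^{\frac12(z\bar\omega^j-\bar z\omega^j)}.
\]
The parameter $\alpha$ is inversely proportional to the twisting angle, so the physical values are real. The case $n=1$ is twisted bilayer graphene (TBG).

Let $\Lambda=\frac43\pi i(\ZZ+\omega\ZZ)$ and $\chi(a)=e^{i\im a}$. Let $L^2_0$ be the space of locally square integrable functions whose $\CC^2$-valued blocks satisfy $\psi(z+a)=\diag(\chi(a),1)\psi(z)$ for $a\in\Lambda$. The bands of $H(\alpha)$ are $\pm E_j(\alpha;k)$, where $E_1\le E_2\le\cdots$ are the singular values of $D_n(\alpha)+k$ on $L^2_0$. Put
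\[
\cA=\{\alpha:E_1(\alpha;\cdot)\equiv0\},\qquad \cB=\{\alpha\notin\cA:E_2(\alpha;0)=0\}.
\]
The set $\cA$ of magic parameters does not depend on $n$ \cite{Yang}. For $n\ge2$, Li and Yang \cite[Theorem 1, Corollary 3.3]{LY} proved that $\cB$ is discrete and that, near the Dirac points $K=0,-i$,
\begin{equation}\label{eq:tri}
\begin{aligned}
&E_1\asymp|k-K|^n&&\text{if }\alpha\notin\cA\cup\cB,\\
&E_1\asymp|k-K|^{n-1},\quad E_2\asymp|k-K|&&\text{if }\alpha\in\cB.
\end{aligned}
\end{equation}
Thus $\cB$ is the set of parameters with Dirac cones. Their theorem leaves open whether $\cB$ has any element, real or complex. We show that every case of the trichotomy occurs infinitely often on the real axis, and we determine where.

\begin{theo}\label{thm:main}
Let $n\ge2$. There are constants $\gamma>0$ and $c_1,c_2\in\RR$, independent of $n$ and of the $t_j$, such that the following holds with
\[
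\cP(\alpha)=\sin\frac{\pi\alpha}{\gamma}+c_1\cos\frac{\pi\alpha}{2\gamma}+c_2\sin\frac{\pi\alpha}{2\gamma}.
\]
\begin{enumerate}
\item For every large integer $j$, the interval $[j\gamma,(j+1)\gamma]$ contains exactly one $\alpha_j\in\cA$, and
\[\alpha_j=(j+\tfrac12)\gamma+o(1).\]
\item There is $j_0$ such that $(\alpha_j,\alpha_{j+1})$ contains a point of $\cB$ for every large $j\equiv j_0\pmod 4$. In particular $\cB\cap\RR$ is infinite.
\item $\cP(\beta)\to0$ as $\beta\to+\infty$ in $\cB\cap\RR$. Conversely, if $\cP$ changes sign at $x\notin(\ZZ+\frac12)\gamma$, then the distance from $x+4j\gamma$ to $\cB\cap\RR$ tends to $0$ as $j\to+\infty$.
\end{enumerate}
\end{theo}

The constant $\gamma$ is defined in \eqref{eq:gamma}. Part (1) applies to TBG as well. It gives $\alpha_{j+1}-\alpha_j\to\gamma$, which is the quantization rule asked for in \cite[Open Problem 1]{Zw} and \cite[\S1.1]{DZZ}.

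\smallsection{Comparison with numerical results}
No machine computation is used in the proofs, and we do not evaluate $\gamma,c_1,c_2$. The spacing computed in \cite{BEWZ} is about $1.515$. With that value, part (1) gives $6.82$ and $8.33$ where \cite[Table 1]{LY} lists $6.795$ and $8.313$. The points of $\cB$ in that table,
\[1.453,\quad 3.358,\quad 4.644,\quad 5.691,\quad 7.506,\quad 9.396,\]
look irregular. However, the fifth exceeds the first by $6.05$ and the sixth exceeds the second by $6.04$, in agreement with the period $4\gamma$ of $\cP$. The table also suggests that every gap $(\alpha_j,\alpha_{j+1})$ meets $\cB$. We prove this only for one gap in four; for all large $j$ it would follow from $|c_1\pm c_2|<\sqrt2$. Our theorem is asymptotic and does not certify the listed values.

\smallsection{Background and related works}
Tarnopolsky--Kruchkov--Vishwanath \cite{TKV} found the flat bands of TBG and observed the regular spacing of the real magic parameters. Becker--Embree--Wittsten--Zworski \cite{BEWZ} characterized $\cA$ spectrally. Watson--Luskin \cite{WL21} proved that a real magic parameter exists, and Becker--Humbert--Zworski \cite{BHZ} proved that there are infinitely many complex ones. To our knowledge it was not known that infinitely many are real. Non-rigorous explanations of the spacing appear in \cite{RGMN,NN}. The closest work is that of Dyatlov--Zeng--Zworski \cite{DZZ}. They found the trichotomy in a scalar model and, for a modified potential, gave a heuristic WKB derivation of the quantization rule.

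Several of our tools are classical. Relation \eqref{eq:three} is a functional equation in the style of Sibuya \cite{Sib}. The function $g$ and the contour deformations follow the steepest descent method of Deift--Venakides--Zhou \cite{DVZ}. The local problem at the origin resembles the one for Freud weights in Kriecherbauer--McLaughlin \cite{KM}.

\smallsection{Structure of the paper}
Section \ref{sec:prot} describes $\cA$ and $\cB$ through a point value and the mean of the protected state of TBG. In Section \ref{sec:wkb} we treat $\bar z$ as an independent variable and analyze the resulting differential equation. Section \ref{sec:rh} turns periodicity into a Riemann--Hilbert problem on a triangle and proves part (1). Section \ref{sec:cone} computes the mean and proves parts (2) and (3).

Below, $\alpha$ is real unless stated otherwise, $o(1)$ refers to $\alpha\to+\infty$, and $c,C$ are positive constants independent of $\alpha$. We write $x\wedge y=x_1y_2-x_2y_1$.

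\section{Protected states}\label{sec:prot}
Let $\mathcal K(\alpha)$ be the real vector space of all $\phi$ such that $\psi=(i\phi_1,\phi_2)\in L^2_0$ and
\[D(\alpha)\psi=0,\qquad \phi(\omega z)=\phi(z)=\overline{\phi(\bar z)}.\]
This space is nonzero. Indeed, $D(\alpha)$ maps rotation invariant functions to those with $\psi(\omega z)=\omega\psi(z)$, with index $1$, as one sees at $\alpha=0$. Its kernel is preserved by $\phi\mapsto\overline{\phi(\bar z)}$. We put
\[z_\pm=\pm\frac{2\pi}{3\sqrt3}+\frac{2\pi i}3,\qquad b(\phi)=\int_{\CC/\Lambda}\phi_2\,dx.\]

\begin{prop}\label{prop:crit}
Let $0\ne\phi\in\mathcal K(\alpha)$. Then $\alpha\in\cA$ if and only if $\phi$ vanishes at $z_+$ or at $z_-$. If $\alpha\notin\cA$ and $n\ge2$, then $\alpha\in\cB$ if and only if $b(\phi)=0$.
\end{prop}

\begin{proof}
Denote the blocks of a vector by $(u_j,v_j)$. In the order $u_n,\dots,u_2,(u_1,v_1),v_2,\dots,v_n$, the operator $D_n(\alpha)$ is triangular. Its diagonal entries are $D(\alpha)$ and copies of $2D_{\bar z}$, which is invertible on each $u_j$.

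The first assertion is the criterion of \cite{TKV,BEWZ}, which we recall. The function $\tilde\psi(z)=(\psi_2(-z),-\psi_1(-z))$ also solves $D(\alpha)\tilde\psi=0$. The Wronskian $\tilde\psi\wedge\psi$ is holomorphic and periodic, hence constant. Symmetry forces $\phi_1(z_\pm)=0$, so the constant is $\phi_2(z_+)\phi_2(z_-)$. If $\psi$ has a zero, multiplying it by a quotient of theta functions with a simple pole there gives a null vector of $D(\alpha)+k$ for every $k$. Otherwise the matrix $(\tilde\psi,\psi)$ conjugates $D(\alpha)$ to $2D_{\bar z}$. Then $0$ is an isolated, algebraically simple eigenvalue of $D(\alpha)$ on $L^2_0$, and $\alpha\notin\cA$.

In the latter case, a null vector of $D_n(\alpha)$ has $u_2=\dots=u_n=0$, $(u_1,v_1)\in\CC\psi$ and $2D_{\bar z}v_{j+1}=-t_jv_j$. The last equation is solvable exactly when $v_j$ has mean zero. So the kernel has dimension $2$ if $b(\phi)=0$, and dimension $1$ otherwise.
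\end{proof}

\begin{rem}
The generalized kernel has dimension $n$ and contains the Jordan chain of constant $v_2,\dots,v_n$. Its Jordan type is therefore $(n)$ or $(n-1,1)$. The pole orders of $(D_n(\alpha)+k)^{-1}$ and of its second exterior power then give \eqref{eq:tri} at $K=0$.
\end{rem}

\section{Complex WKB analysis}\label{sec:wkb}
\subsection{Complexification}
Replace $\bar z$ by $w$ in $U$, and put $V(z,w)=U(-z,-w)$ and $Q=UV$. Consider
\begin{equation}\label{eq:ode}
\partial_wy_1=-\tfrac\alpha2Uy_2,\qquad \partial_wy_2=\tfrac\alpha2Vy_1 .
\end{equation}
Every $\phi\in\mathcal K(\alpha)$ is an entire fundamental matrix of \eqref{eq:ode}, taken at $w=\bar z$, times a holomorphic function of $z$. So $\phi$ extends to an entire solution. Wedge products of solutions depend only on $z$. If $y$ is a solution, so are
\[
y(\omega z,\bar\omega w),\quad \overline{y(\bar z,\bar w)},\quad (\bar y_2,\bar y_1)(-\bar z,-\bar w),\quad \diag(\chi(a),1)\,y(z-a,w-\bar a)\ \ (a\in\Lambda).
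\]
With $\varrho=|z|^{1/2}+|w|$, Taylor expansion gives
\begin{equation}\label{eq:taylor}
U=\tfrac32z+\tfrac38w^2+\cO(\varrho^5),\qquad V=-\tfrac32z+\tfrac38w^2+\cO(\varrho^5),
\end{equation}
and the $w$-derivatives of the errors are $\cO(\varrho^4)$. Moreover $U(z,0)=\frac32z\,\upsilon(z)$, where $\upsilon(z)=\sum_k(z/2)^{3k}/(3k+1)!$ satisfies $|\upsilon-1|<\frac12$ for $|z|<4.4$. On this disc put $m(z)=(\upsilon(z)/\upsilon(-z))^{1/4}$. Define solutions $y_a$, $a\in\Lambda$, by
\[
y_0(z,0)=(m(z),-1/m(z)),\qquad y_a(z,w)=\diag(\chi(a),1)\,y_0(z-a,w-\bar a).
\]
We shall use
\[
N_a(z,w)=\int_{\bar a}^w(y_a)_2(z,w')\,dw',\qquad n_a(z)=\frac{N_a(z,0)}{y_0\wedge y_a}.
\]

Let $a_0=\frac43\pi i$ and $a_\pm=\pm\frac43\pi e^{\pm i\pi/6}$, so that $\chi(a_0)=\bar\omega$ and $\chi(a_\pm)=\omega$. The map $R_\pm z=\omega^{\pm1}(z-a_0)$ is the rotation about $z_\pm$ with $0\mapsto a_\pm\mapsto a_0\mapsto0$. Put
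\[J(z)=\pm e^{-i\pi/6}\,y_0\wedge y_{a_0},\]
with a fixed sign chosen in Lemma \ref{lem:wkb}. The symmetries above give
\begin{equation}\label{eq:Jsym}
J(-\bar z)=J(a_0+\bar z)=\overline{J(z)}.
\end{equation}

\subsection{Asymptotics of the Wronskian}
Let $\cR$ be the closed rhombus with vertices $0,a_+,a_0,a_-$. The next lemma shows that one straight path of integration serves all $z\in\cR$.

\begin{lemm}\label{lem:Q}
If $z\in\cR$ and $w\in[0,\bar a_0]$, then $Q(z,w)\notin(-\infty,0]$, except at $(0,0)$ and $(a_0,\bar a_0)$.
\end{lemm}

\begin{proof}
By the argument principle in $z$, and Hurwitz's theorem for $w=0,\bar a_0$, it suffices to treat $z\in\partial\cR$. Since $Q(-\bar z,-\bar w)=\overline{Q(z,w)}$ and $Q(a_0-z,\bar a_0-w)=Q(z,w)$, we may take $z=\frac2{\sqrt3}re^{i\pi/6}$ and $w=-\frac2{\sqrt3}it$ with $0\le r,t\le2\pi/\sqrt3$.

Put $f_j(x)=\sum_{k\ge0}x^{6k+j}/(6k+j)!$. Expanding $Q=2\sum_{l=0}^2\bar\omega^l\cos\frac{\sqrt3}2(z\bar\omega^l+w\omega^l)$ gives $Q/6=Q_0+\omega Q_1+\bar\omega Q_2$, where
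\begin{gather*}
Q_0=f_0(r)f_4(t)+f_3(r)f_1(t),\qquad Q_1=f_1(r)f_5(t)+f_4(r)f_2(t),\\
Q_2=f_2(r)f_0(t)+f_5(r)f_3(t).
\end{gather*}
We must exclude $Q_1=Q_2\ge Q_0$. Write $f_j=x^jF_j/j!$ and $\tau=rt<13.16$. For $0\le x\le2\pi/\sqrt3$ we have $x^6<2279$ and
\[
F_0\ge\dots\ge F_5\ge1,\quad F_2\le1.114,\quad F_0\le1+\frac{x^6}{717},\quad F_1\ge F_2+\frac{x^6}{6720}.
\]
If $t=0<r$, then $Q_1<Q_2$. If $t>0$ and $\tau\le5$, then $Q_1<Q_0$, because the ratios of corresponding terms are at most $\tau/5$ and $\tau/8$. For $\tau>5$ use
\begin{gather*}
\frac{f_2(r)f_0(t)}{r^2}\le0.557+\frac{t^6F_2(r)}{1434},\\
f_5(r)f_3(t)\le\min\Big(\frac{\tau^2}{120}f_3(r)f_1(t),\ \frac\tau{15}f_4(r)f_2(t)\Big).
\end{gather*}
For $5<\tau\le7.5$ this gives
\[
\frac{Q_0-Q_2}{r^2}\ge\frac\tau6\Big(1-\frac{\tau^2}{120}\Big)-0.557+t^6F_2(r)\Big(\frac1{24\tau^2}-\frac1{1434}\Big)>0 .
\]
For $\tau\ge7.5$ it gives
\[
\frac{Q_1-Q_2}{r^2}\ge\frac{\tau^2}{48}\Big(1-\frac\tau{15}\Big)-0.557+\frac{\tau^5}{806400}+t^6F_2(r)\Big(\frac1{120\tau}-\frac1{1434}\Big).
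\]
If $\tau\le11.9$, the first term exceeds $0.58$ and the last two are positive. If $11.9\le\tau<13.16$, the right side exceeds $0.44-0.557+0.29-0.17>0$.
\end{proof}

On the segment $w=-is$, $0\le s\le\frac43\pi$, put $P_1=-iU$ and $P_2=iV$. Let
\[\Sigma=\{|z|\le r_0,\ |\arg(-iz)|\le\tfrac5{12}\pi\},\qquad \delta=\pi/24.\]
By \eqref{eq:taylor}, for small $r_0$ and $s_0$,
\begin{equation}\label{eq:cone}
\re(e^{-i\delta}P_1)\ge c\varrho^2,\qquad \re(e^{i\delta}P_2)\ge c\varrho^2\qquad(z\in\Sigma,\ s\le s_0).
\end{equation}
After decreasing $r_0$, Lemma \ref{lem:Q} therefore holds on the union $\cR'$ of $\cR$, $\Sigma$, $a_0-\Sigma$ and the discs of radius $r_0$ about $a_\pm$. On $\cR'$ define, with the principal root,
\[\lambda=\sqrt{Q(z,-is)},\qquad S(z)=\frac12\int_0^{4\pi/3}\lambda\,ds.\]
The function $S$ has the symmetries \eqref{eq:Jsym}.

\begin{lemm}\label{lem:wkb}
For large $\alpha$ and $z\in\cR'$,
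\[
J=2e^{\alpha S+\epsilon},\qquad |\epsilon|+|\partial_\alpha\epsilon|\le\frac C{1+\alpha\min(|z|,|z-a_0|)^{3/2}} .
\]
On $\Sigma$ we have $|n_{a_0}|\le C\alpha^{-1/3}$. The functions $\epsilon(\alpha^{-2/3}Z)$ and $\alpha^{1/3}n_{a_0}(\alpha^{-2/3}Z)$ converge locally uniformly for $Z\ne0$, $|\arg(-iZ)|\le\frac5{12}\pi$.
\end{lemm}

\begin{proof}
By symmetry and continuity, assume $z\neq0$ and $\im z\le\frac23\pi$. At $s=0$ we have $P_1/\lambda=m(z)^2$. Extend $m$ along the segment by $m=(P_1/\lambda)^{1/2}$, and write
\[y_0=e^{\frac\alpha2\int_0^s\lambda}\big(\eta_+(m,-1/m)+\eta_-(m,1/m)\big).\]
With $\mu=\partial_sm/m$, equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:eta}
\eta_+'=-\mu\eta_-,\qquad \eta_-'=-\alpha\lambda\eta_--\mu\eta_+,\qquad \eta_+(0)=1,\quad\eta_-(0)=0.
\end{equation}
At $s=\frac43\pi$ we have $P_1/\lambda=-\bar\omega\,m(z-a_0)^2$, so $y_{a_0}=\pm e^{i\pi/6}(m,1/m)$ there. Choose the sign of $J$ so that $J=2e^{\alpha S}\eta_+(\frac43\pi)$.

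Lemma \ref{lem:Q}, \eqref{eq:taylor} and \eqref{eq:cone} give $|m|\asymp1$, $\re\lambda\ge c\varrho^2$ and $|\mu|\le C(1+|z|s\varrho^{-4})$. Hence $\int|\mu|\,ds\le C$ and $|\mu|\le C/\varrho$. By Gronwall's inequality, $\eta_\pm$ are bounded. Duhamel's formula for $\eta_-$, together with
\[\int_{s'}^{4\pi/3}|\mu(s)|\,e^{-\alpha\re\int_{s'}^s\lambda}\,ds\le\frac C{\alpha\varrho(s')^3},\]
shows that
\begin{equation}\label{eq:tail}
|\eta_+(\tfrac43\pi)-\eta_+(s)|\le C\alpha^{-1}\varrho(s)^{-3}.
\end{equation}
Taking $s=0$ bounds $\epsilon$ when $\alpha|z|^{3/2}$ is large.

For the remaining $z$ we use \eqref{eq:cone}. It shows that $-\re(e^{-i\delta}(y_0)_1\overline{(y_0)_2})$ increases on $[0,s_0]$. So $-(y_0)_1/(y_0)_2$ stays in the half-plane $\re(e^{-i\delta}\,\cdot)>0$, while $m^2$ stays in a compact subset of that half-plane. Thus $|\eta_-/\eta_+|\le C$, and $\log\eta_+=-\int\mu\eta_-/\eta_+$ is bounded on $[0,s_0]$. Now apply \eqref{eq:tail} at $s_0$. All of this holds for complex $\alpha$ with $|\im\alpha|\le1$, so Cauchy's estimate bounds $\partial_\alpha\epsilon$.

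Under $z=\alpha^{-2/3}Z$, $s=\alpha^{-1/3}s'$, the system \eqref{eq:eta} has a limit on each interval $s'\le L$, by \eqref{eq:taylor}. By \eqref{eq:tail}, the range $s'\ge L$ contributes $\cO(L^{-3})$. This proves convergence of $\epsilon$. The same estimates, run backwards from $s=\frac43\pi$, show that $y_{a_0}/J$ is $e^{-\frac\alpha2\int_0^s\lambda}$ times a bounded vector which converges after rescaling. The exponential is at most $e^{-c\alpha s^3}$, and the claims about $n_{a_0}$ follow.
\end{proof}

\subsection{Turning points}
Let $T$ be the closed triangle with vertices $0,z_+,z_-$. We call $[0,z_\pm]$ its \emph{diagonals} and $[z_-,z_+]$ its \emph{edge}. Put $T_\pm=T\cap\{\pm\re z\ge0\}$, and let $T'_\pm$ be the union of $T_\pm$ with $\{z\in T:|z|\le r_0,\ |\arg(-iz)|\le\pi/12\}$. On $T'_\pm$ and near $z_\pm$ define
\[
\kappa_\pm=\frac{S+S\circ R_\pm^{-1}-S\circ R_\pm}2,\qquad \cJ_\pm=\frac{J\cdot(J\circ R_\pm^{-1})}{J\circ R_\pm},\qquad M_\pm=n_{a_0}-n_{a_\pm}.
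\]
By \eqref{eq:Jsym}, $\kappa_\pm$ is real and $\cJ_\pm$ is positive on the diagonal $[0,z_\pm]$. On the half of the edge in $T_\pm$ we have $|\cJ_\pm|=J$. Also $\kappa_-(z)=\overline{\kappa_+(-\bar z)}$, and likewise for $\cJ_\pm$.

Let $\Delta_\pm$ be the triangle in the $w$-plane with vertices $w_0=0$, $w_1=\bar a_0$, $w_2=\bar a_\pm$. Put $\varpi=\frac12\sqrt{-Q}\,dw$.

\begin{lemm}\label{lem:turn}
For $z\in T'_\pm\setminus\{0\}$, $Q(z,\cdot)$ has exactly one zero $w_*$ in $\Delta_\pm$. It is a simple zero of $U$ for the sign $+$, and of $V$ for the sign $-$. There are paths from $w_*$ to each $w_j$ along which $\re\int_{w_*}^w\varpi$ is strictly increasing, for a suitable branch. Their integrals $\kappa^j$ satisfy
\[
\kappa^0+\kappa^1=S(z),\quad \kappa^0+\kappa^2=S(R_\pm^{-1}z),\quad \kappa^1+\kappa^2=S(R_\pm z).
\]
In particular $\kappa_\pm=\kappa^0$ and $\re\kappa_\pm>0$.
\end{lemm}

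\begin{proof}
The form $Q\,dw^2$ is invariant under lattice translations and under rotations by $\pi/3$. So Lemma \ref{lem:Q} on $\cR'$ shows that $\arg(-Q\,dw^2)\in(-\pi,\pi)$ along each side of $\Delta_\pm$. At a vertex, consider on each of the two sides the branch of $\varpi$ with positive real part in the direction leaving the vertex. These branches agree: at $w=0$ both equal $\frac34z(\upsilon(z)\upsilon(-z))^{1/2}dw$, and the other vertices are alike. Hence $\arg(-Q\,dw^2)$ jumps by $-\frac23\pi$ at each vertex as we go counterclockwise. So $Q$ has winding number $1$. The factor that vanishes is independent of $z$, and $U(z_+,\bar z_+)=V(z_-,\bar z_-)=0$.

Three arcs of $\{\re\int_{w_*}^w\varpi=0\}$ leave $w_*$. By the maximum principle they end at distinct boundary points. Each closed side contains at most one point of this set. Thus the arcs cut $\Delta_\pm$ into three regions, each containing one vertex. In each region, follow the gradient line from $w_*$ until it reaches a side, and then follow that side to the vertex. The identities follow from Cauchy's theorem.
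\end{proof}

\begin{lemm}\label{lem:airy}
Uniformly on compact subsets of $T'_\pm\setminus\{0\}$,
\[
|\cJ_+^{1/2}M_+|=\alpha^{-1/2}(c(z)+o(1)),\qquad |\cJ_-^{1/2}M_-|=o(\alpha^{-5/6}),
\]
where $c(z)$ is continuous and positive.
\end{lemm}

\begin{proof}
Write $x_0,x_1,x_2$ for $y_0,y_{a_0},y_{a_\pm}$, with indices modulo $3$. Put
\[Y_j=\mathcal E^{-1}(x_{j+1}\wedge x_{j+2})\,x_j,\qquad \mathcal E^2=(x_0\wedge x_1)(x_1\wedge x_2)(x_2\wedge x_0).\]
Then $\sum Y_j=0$ and $Y_0\wedge Y_1=1$. So $\mathcal N=\sum_j\int_w^{w_j}(Y_j)_2$ does not depend on $w$. Taking $w=0$ gives $|\mathcal N|=|\cJ_\pm^{1/2}M_\pm|$.

Now take $w=w_*$ and the paths of Lemma \ref{lem:turn}. By compactness these can be chosen with uniform bounds. Lemma \ref{lem:wkb} gives $|Y_j(w_j)|\asymp e^{-\alpha\re\kappa^j}$, and $Y_j(w_j)$ is the eigenvector that grows towards $w_*$. Let $r=|w-w_*|$. Along the path we have a system of the form \eqref{eq:eta}, with $|m|\asymp r^{\pm1/4}$, $|\mu|\le C/r$ and $\re\lambda\ge cr^{1/2}$. Duhamel's formula gives $|\eta_+-1|+|\eta_-|\le C/(\alpha r^{3/2})$ once $\alpha r^{3/2}$ is large. In that range
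\[
|(Y_j)_1|\le Cr^{\pm1/4}e^{-c\alpha r^{3/2}},\qquad |(Y_j)_2|\le Cr^{\mp1/4}e^{-c\alpha r^{3/2}}.
\]

In a variable $\xi$ proportional to $\alpha^{2/3}(w-w_*)$, the equation for $(\alpha^{\pm1/6}y_1,\alpha^{\mp1/6}y_2)$ converges to Airy's system. Any subsequential limits of the rescaled $Y_j$ decay in three different sectors, sum to zero, and have Wronskian $1$. For the sign $+$, after relabelling, their second components are therefore $c'\omega^j\Ai(\omega^j\xi)$, with $|c'|>0$ fixed by the Wronskian. Each has integral $c'/3$ along its ray. Dominated convergence gives the first claim. For the sign $-$, the second components are a common multiple of the derivatives of the first components. Their integrals sum to zero, since the first components do. This gives the second claim.
\end{proof}

\subsection{The phase function}
Let $g$ be the function that is continuous on $T$, holomorphic inside, real on $T\cap i\RR$, and satisfies
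\[\re g=\re\kappa_\pm\quad\text{on }\partial T\cap T_\pm.\]
Put $h_\pm=g-\kappa_\pm$ and
\begin{equation}\label{eq:gamma}
\vartheta=-\im g(z_+),\qquad \gamma=\frac\pi{2\vartheta}.
\end{equation}
Let $\zeta$ map $T$ conformally onto the upper half-plane, with $\zeta(0)=0$ and $\zeta(z_\pm)=\pm1$. The midpoint of the edge goes to $\infty$. At each vertex, $\zeta$ is holomorphic in $z$ and ramified to order $3$. We regard functions on $T$ also as functions of $\zeta$.

\begin{lemm}\label{lem:phase}
We have $\vartheta>0$ and, if $r_0$ is small, $\re h_\pm>0$ on $T'_\pm\setminus\partial T$. There are $h_0,h_1>0$ such that
\[h_\pm=\mp i\vartheta-ih_1(\zeta\mp1)+\cO(|\zeta\mp1|^2)\quad\text{near }\zeta=\pm1,\]
and, as $\zeta\to0$ nontangentially,
\begin{equation}\label{eq:h0}
\kappa_\pm=h_0(\pm\zeta)^{1/2}+\cO(|\zeta|^{2/3}),\qquad h_\pm=h_0(\mp\zeta)^{1/2}+\cO(|\zeta|^{2/3}).
\end{equation}
\end{lemm}

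\begin{proof}
By symmetry it suffices to take the sign $+$. We have $\kappa_+=\frac i2\int_0^{w_*}\sqrt Q\,dw$, with the root continued from $[0,\bar a_0]$. For small $z$, \eqref{eq:taylor} gives $w_*\sim-2i\sqrt z$, and scaling gives the formula for $\kappa_+$ in \eqref{eq:h0}, also on the diagonal. The Schwarz integral then gives $g=h_0(\zeta^{1/2}+(-\zeta)^{1/2})+\cO(|\zeta|^{2/3})$ nontangentially. This proves \eqref{eq:h0}.

We claim that $\re\kappa_+'(iy)>0$ for $0<y<\frac23\pi$. Put $\sigma=\frac{\sqrt3}4(z+w)$ and $F(\sigma)=2e^{\sqrt3\sigma}\cos(\sigma+\frac\pi3)$. Then
\[
U=e^{(z-w)/2}p,\quad V=e^{(w-z)/2}q,\quad p=1-e^{-3z/2}F(\sigma),\quad q=1-e^{3z/2}F(-\sigma),
\]
and $(\partial_z-\partial_w)Q=\frac32(q-p)$. Take $z=iy$. Integrate down the imaginary axis, where $q=\bar p$, and then along the horizontal segment $I$ ending at $w_*$. The vertical part and the boundary term contribute imaginary numbers to $\kappa_+'$. Therefore
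\begin{equation}\label{eq:kprime}
\re\kappa_+'(iy)=\frac38\int_I\im\frac{p-q}{\sqrt{pq}}\,dw .
\end{equation}

The turning point $\sigma_*$ satisfies $F(\sigma_*)=e^{3iy/2}\notin\RR$, so it is not real. Since $\im\sigma_*<0$ for small $y$, this holds for all $y$. Also $0<\re\sigma_*<\pi/2$, because $w_*$ is interior to $\Delta_+$. On a horizontal line in the lower half-plane, $\arg F$ increases strictly, by $\pi$ over each interval of length $\pi$. Hence $p=1-F(\sigma)/F(\sigma_*)$ has positive imaginary part between $-\bar\sigma_*$ and $\sigma_*$. As $q(\sigma)=\overline{p(-\bar\sigma)}$, we get $\im p>0>\im q$ on $I\setminus\{w_*\}$. So $\sqrt p/\sqrt q$ lies in the upper half-plane and its inverse in the lower one. Thus \eqref{eq:kprime} is positive.

Now $\re g$ is even in $\re z$. So $\re h_+$ has positive outward normal derivative on the vertical side of $T_+$, and it vanishes on the other two sides. By the maximum principle it is positive on $T_+\setminus\partial T$. By \eqref{eq:h0} the same holds on $T'_+\setminus\partial T$. Schwarz reflection and Hopf's lemma give $ih_+'(\zeta)>0$ for $0<\zeta\le1$. Since $h_+(0)=0$ and $h_+(1)=-i\vartheta$, we obtain $\vartheta>0$ and $h_1>0$.
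\end{proof}

\section{Quantization of magic angles}\label{sec:rh}
\subsection{A Riemann--Hilbert problem}
Let $\alpha$ be large and $0\neq\phi\in\mathcal K(\alpha)$. Put
\[A(z)=y_0\wedge\phi,\qquad B(z)=-\omega A(z-a_0)/J(z).\]
Then $A(\omega z)=A(z)=\overline{A(\bar z)}$ and $y_a\wedge\phi=\chi(a)A(z-a)$. Since $J\ne0$ on $T$, we have $A\not\equiv0$. As $A(z_\pm-a_0)=A(z_\pm)$, we also have
\begin{equation}\label{eq:zero}
\phi(z_\pm)=0\iff A(z_\pm)=0 .
\end{equation}

Wedge the identity $(y_{a_0}\wedge y_{a_\pm})y_0+(y_{a_\pm}\wedge y_0)y_{a_0}+(y_0\wedge y_{a_0})y_{a_\pm}=0$ with $\phi$. With $R=R_\pm$, the symmetries turn the result into
\begin{equation}\label{eq:three}
J(Rz)A(z)+\omega J(R^{-1}z)A(Rz)+\bar\omega J(z)A(R^{-1}z)=0 .
\end{equation}
Put $W=1/|\cJ_\pm|$ on $\partial T\cap T_\pm$. This is a positive Lipschitz function on $\partial T$, even in $\re z$. On the diagonal, $R^{-1}z=\overline{z-a_0}$, so the last two terms of \eqref{eq:three} are conjugate. On the edge, $z-a_0=\bar z$. We obtain
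\begin{equation}\label{eq:bc}
A\in\RR\ \text{ and }\ 2\re B=WA\ \text{ on the diagonals},\qquad B=e^{-i\pi/3}W\bar A\ \text{ on the edge}.
\end{equation}

Let $G$ be continuous and nonvanishing on $T$, holomorphic inside, positive on $T\cap i\RR$, with $|G|^2=W$ on $\partial T$. Put
\[
\Theta_\pm=G^2\cJ_\pm,\qquad \rho=\Big(\frac{1-\zeta}{1+\zeta}\Big)^{1/6},\qquad f=\frac{GA}\rho,\qquad u=\frac B{G\rho}.
\]
Here $\rho>0$ on the diagonals, and $\arg\rho=-\pi/6$ on the edge. We write $\Theta$ for $\Theta_\pm$ on $T_\pm$. Then $|\Theta|=1$ on $\partial T$, and $\Theta=G/\bar G$ on the diagonals. So \eqref{eq:bc} becomes
\begin{equation}\label{eq:RH}
f=\bar u+\mathbf 1_{[-1,1]}\Theta u\qquad(\zeta\in\RR).
\end{equation}
Let $H^2$ be the Hardy space of the upper half-plane and $u_\infty=u|_{\zeta=\infty}$. Then $u-u_\infty$ and $f-\bar u_\infty$ belong to $H^2$.

By \eqref{eq:bc}, $\re(AB)=\frac12W|A|^2$ on all of $\partial T$. Hence $B$ has no zeros inside $T$, and $|G^2A/B|\le2$ on $\partial T$. As $A/B$ is meromorphic near $T$, it has no poles on $T$. The maximum principle gives
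\begin{equation}\label{eq:fu}
|f|\le2|u|\quad\text{in }T.
\end{equation}

We next estimate $G$ and $\Theta_\pm$. By Lemma \ref{lem:wkb}, $\log(2W)=-2\alpha\re g+\varepsilon$, where $\varepsilon$ is even in $\zeta$ and $|\varepsilon|+|\partial_\alpha\varepsilon|\le C(1+\alpha\min(1,|\zeta|)^{1/2})^{-1}$. Hence
\begin{equation}\label{eq:G}
G=\frac1{\sqrt2}\exp\Big(-\alpha g+\frac1{2\pi i}\int_\RR\frac{\zeta\,\varepsilon(\tau)}{\tau^2-\zeta^2}\,d\tau\Big),\qquad \Theta_\pm=e^{-2\alpha h_\pm+\varepsilon_\pm}.
\end{equation}
This formula and Lemma \ref{lem:wkb} have the following consequences.
\begin{itemize}
\item We have $|G|\asymp e^{-\alpha\re g}$ on $T$ and $|\re\varepsilon_\pm|\le C$ on $T'_\pm$. On nontangential rays at $\zeta=0$, $\partial_\alpha\varepsilon_\pm$ is bounded.
\item Both $\varepsilon_\pm$ and $\partial_\alpha\varepsilon_\pm$ tend to $0$ locally uniformly off $\partial T$. They also do so uniformly near $\zeta=\pm1$, by Schwarz reflection: their real parts vanish on the real axis and tend to $0$ uniformly nearby.
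\item By \eqref{eq:h0} and dominated convergence, $G(\alpha^{-2}\xi)$ and $\Theta_\pm(\alpha^{-2}\xi)$ converge for each $\xi$ with $\im\xi>0$ in the sectors corresponding to $T'_\pm$.
\end{itemize}

\subsection{The integral equation}
Let $\Gamma$ be the polygon through $-1,\,-1+i,\,0,\,1+i,\,1$ in the $\zeta$-plane. Split it into the vertical segments $\Gamma_\pm$ at $\pm1$ and the rest, $\Gamma_0$. By Lemma \ref{lem:phase},
\begin{equation}\label{eq:decay}
|\Theta|\le Ce^{-c\alpha|\zeta|^{1/2}}\ \text{ on }\Gamma_0,\qquad |\Theta|\le(1+o(1))e^{-c\alpha\im\zeta}\ \text{ on }\Gamma_\pm .
\end{equation}
Integrate \eqref{eq:RH} against $(\tau-\bar\zeta)^{-1}$ and deform $[-1,1]$ to $\Gamma$. This gives
\begin{equation}\label{eq:int}
u=u_\infty+\sum_{\bullet\in\{-,0,+\}}\sH_\bullet u,\qquad \overline{\sH_\bullet v(\zeta)}=\frac1{2\pi i}\int_{\Gamma_\bullet}\frac{\Theta(\tau)v(\tau)}{\tau-\bar\zeta}\,d\tau\quad(\im\zeta>0).
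\end{equation}
We use two standard facts \cite{Dur}. Restriction from $H^2$ to a ray is bounded into $L^2$. For a vertical ray starting on $\RR$, its norm is at most $2^{-1/2}$ (Fej\'er--Riesz). Since $\int_\RR\overline{\sH_\bullet v_1}\,v_2=-\int_{\Gamma_\bullet}\Theta v_1v_2$ for $v_2\in H^2$, it follows that $\|\sH_\bullet v\|_{H^2}\le C\|\Theta v\|_{L^2(\Gamma_\bullet)}$.

\begin{lemm}\label{lem:gap}
For each $\bullet$, $\limsup_{\alpha\to\infty}\|\sH_\bullet\|_{H^2\to H^2}<1$.
\end{lemm}

\begin{proof}
The Fej\'er--Riesz inequality and \eqref{eq:decay} give $\|\sH_\pm\|\le\frac12+o(1)$.

For $\sH_0$, let $v_1,v_2$ be unit vectors in $H^2$ and put $\ell=(1-i\alpha\zeta)^{-1}$. Then $\ell=\cO(1/\alpha)$ on $\Gamma_\pm$ and on $\RR\setminus[-1,1]$, while $\Theta(1-\ell)=\cO(1/\alpha)$ on $\Gamma_0$. By Lemma \ref{lem:turn}, $W\le C$; fix $c>0$ with $cW\le1$. Since $\int_\RR G^2\ell v_1v_2=0$,
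\[
\int_{\Gamma_0}\Theta v_1v_2=\int_{-1}^1(\Theta-cG^2)\,\ell v_1v_2+\cO(1/\alpha).
\]
On $[-1,1]$ we have $|\Theta-cG^2|=1-cW$. So the left side has modulus at most $1-\frac c2\int_{-1}^1W|v_1|^2+\cO(1/\alpha)$.

Suppose that this modulus tends to $1$ along a sequence $\alpha\to\infty$. In the variable $\xi=\alpha^2\zeta$, $W$ is bounded below on bounded intervals. So the unitarily rescaled $v_1$ tends to $0$ in $L^2_{\rm loc}(\RR)$. By Cauchy's formula it tends to $0$ in $L^2$ on bounded parts of the rescaled $\Gamma_0$. Then \eqref{eq:decay} forces $\int_{\Gamma_0}\Theta v_1v_2\to0$, a contradiction.
\end{proof}

Put $\zeta_0=0$ and $\zeta_\pm=\pm1$, with local scales $d_0=\alpha^{-2}$ and $d_\pm=(\alpha h_1)^{-1}$.

\begin{lemm}\label{lem:local}
We have $u_\infty\ne0$. If $|u_\infty|=1$, then $u$ is bounded on compact subsets of the upper half-plane, uniformly in $\alpha$. On $\Gamma_\bullet$ and for $|\zeta-\zeta_\bullet|\le\frac12$,
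\[u(\zeta)=u_\infty+\cO(1/\alpha)+v_\bullet\big((\zeta-\zeta_\bullet)/d_\bullet\big),\]
with $v_\bullet$ bounded in $H^2$. Moreover $v_0=\mathcal V(u_\infty)+o(1)$ in $H^2$, for a fixed real-linear map $\mathcal V:\CC\to H^2$.
\end{lemm}

\begin{proof}
Let $\mathfrak m=\int_\Gamma|\Theta u|\,|d\tau|$. Write $u=u^\bullet+\sH_\bullet u$. By \eqref{eq:int}, $|u^\bullet-u_\infty|\le C\mathfrak m$ on the stated sets. The function $v=\sH_\bullet u\in H^2$ solves $v=\sH_\bullet u^\bullet+\sH_\bullet v$. So Lemma \ref{lem:gap} and \eqref{eq:decay} give $\|v\|\le Cd_\bullet^{1/2}(|u_\infty|+\mathfrak m)$. By Cauchy--Schwarz,
\[\int_{\Gamma_\bullet}|\Theta u|\,|d\tau|\le Cd_\bullet(|u_\infty|+\mathfrak m).\]
Summing gives $\mathfrak m\le C|u_\infty|/\alpha$, which proves all but the last claim.

After rescaling, $\Theta$ converges on the rays of $\Gamma_0$ under the bound \eqref{eq:decay}. Hence $\sH_0$ converges strongly to an operator $\sH_0^\infty$ of norm less than $1$, and $\sH_0$ applied to constants converges in $H^2$. The Neumann series gives the last claim with $\mathcal V=(1-\sH_0^\infty)^{-1}\sH_0^\infty$.
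\end{proof}

\subsection{The protected state near the corners}
Let $K_\nu$ be the modified Bessel function and $k_\nu(t)=\sqrt{2t/\pi}\,e^tK_\nu(t)$. For $\nu=\frac13,\frac23$, this function is positive on $\RR_+$, tends to $1$ at infinity, and behaves like a multiple of $t^{1/2-\nu}$ at $0$. The connection formula for $K_\nu$ gives $k_\nu(te^{i\pi})-k_\nu(te^{-i\pi})=2i\cos(\pi\nu)e^{-2t}k_\nu(t)$. Cauchy's formula then yields the known identity (see \cite{Boyd})
\begin{equation}\label{eq:bessel}
k_\nu(s)=1-\frac{\cos\pi\nu}\pi\int_0^\infty\frac{e^{-2t}k_\nu(t)}{s+t}\,dt .
\end{equation}
Put $\theta=\alpha\vartheta=\pi\alpha/(2\gamma)$ and $\theta'=\theta+\pi/4$, and let
\[u_\pm(t)=e^{\pm i\theta'}u(\pm1+id_\pm t),\qquad X=A\,\cJ_\pm^{-1/2}\ \text{ near }z_\pm.\]

\begin{prop}\label{prop:corner}
For large $\alpha$, the space $\mathcal K(\alpha)$ is one-dimensional. It has a generator, continuous in $\alpha$, with $|u_\infty|=1$ and $u_\infty=ie^{i\theta'}+o(1)$. For this generator, uniformly for bounded $t>0$,
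\begin{equation}\label{eq:upm}
u_-=ik_{1/3}+o(1)\,t^{1/6},\qquad u_+=-\cos2\theta\;k_{2/3}-i\sin2\theta\;k_{1/3}+o(1)\,t^{-1/6}.
\end{equation}
Moreover $X(z_-)\ne0$ and $\alpha^{1/6}X(z_+)=-c\cos2\theta+o(1)$. If $X(z_+)=0$, then $|u_+|\le Ct^{1/6}$ for $t\le1$.
\end{prop}

\begin{proof}
Normalize $|u_\infty|=1$, and pass to any sequence $\alpha\to\infty$ along which $u_\infty$ and $e^{i\theta}$ converge. By Lemma \ref{lem:phase} and \eqref{eq:G}, $\Theta(\pm1+id_\pm t)=e^{\pm2i\theta-2t}(1+o(1))$. As in Lemma \ref{lem:local}, $u_\pm$ converges to the unique solution in $\CC+H^2(\re t>0)$ of
\[
\overline{u_\pm(s)}=\overline{e^{\pm i\theta'}u_\infty}+\frac1{2\pi}\int_0^\infty\frac{e^{-2t}u_\pm(t)}{s+t}\,dt,\qquad s>0.
\]
By \eqref{eq:bessel}, that solution is
\begin{equation}\label{eq:lim}
\re(e^{\pm i\theta'}u_\infty)\,k_{2/3}+i\im(e^{\pm i\theta'}u_\infty)\,k_{1/3}.
\end{equation}

We now control $t\to0$. The function $X$ is holomorphic near $z_\pm$ and real on the line through $0$ and $z_\pm$. By \eqref{eq:three}, $X+\omega X\circ R+\bar\omega X\circ R^{-1}=0$. In $T$,
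\begin{equation}\label{eq:X}
X=\Theta^{-1/2}\rho f,\qquad X\circ R=-\bar\omega\,\Theta^{1/2}\rho u .
\end{equation}
So in each of the six triangles around $z_\pm$, $X$ is a linear combination of these two functions or of their conjugates. By \eqref{eq:fu} and Lemma \ref{lem:local}, the functions $\alpha^{\pm1/6}X(z_\pm+\alpha^{-1/3}Z)$ are bounded in $L^2$ on every annulus centered at $Z=0$. They therefore form a normal family on $\CC$. By \eqref{eq:X}, $t^{\pm1/6}u_\pm$ converges as a holomorphic function of $t^{1/3}$ near $t=0$. This also gives the final assertion.

In particular the limit of $t^{-1/6}u_-$ is bounded at $0$. So the coefficient of $k_{2/3}$ in \eqref{eq:lim} vanishes for the sign $-$. Hence $u_\infty=\pm ie^{i\theta'}+o(1)$, uniformly over normalized elements of $\mathcal K(\alpha)$. The real-linear map $\phi\mapsto u_\infty$ is thus injective and not onto, so $\dim\mathcal K(\alpha)=1$. Kernels of constant dimension of a continuous Fredholm family vary continuously. Choosing the sign $+$ gives the required generator.

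Now $e^{i\theta'}u_\infty=-e^{2i\theta}+o(1)$, and \eqref{eq:upm} follows from \eqref{eq:lim}. Let $t\to0$ in the second formula of \eqref{eq:X}. This gives $X(z_-)\ne0$. At $z_+$ the phases multiply to $-\bar\omega e^{-i\pi/4}e^{-i\pi/12}=1$, which gives the formula for $X(z_+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (1)]
By Proposition \ref{prop:crit}, \eqref{eq:zero} and Proposition \ref{prop:corner}, the large positive elements of $\cA$ are the zeros of a real continuous function of the form $\cos(\pi\alpha/\gamma)+o(1)$. So they lie within $o(1)$ of $(\ZZ+\frac12)\gamma$, and there is at least one near each large point of that set.

It remains to exclude pairs $\alpha\ne\tilde\alpha$ in $\cA$ with $\alpha\to\infty$ and $\alpha-\tilde\alpha\to0$. For such a pair, $u,f,\tilde u,\tilde f$ are $\cO(|\zeta\mp1|^{1/6})$ at $\pm1$. Cauchy's theorem gives $\int_\RR(f\tilde u-\tilde fu)(1-\zeta^2)^{-1}d\zeta=0$. Insert \eqref{eq:RH}, take real parts and deform the contour to get
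\begin{equation}\label{eq:pair}
\re\int_\Gamma\frac{\Theta-\tilde\Theta}{\alpha-\tilde\alpha}\,\frac{u\tilde u}{1-\zeta^2}\,d\zeta=0 .
\end{equation}
By \eqref{eq:G}, $\partial_\alpha\Theta=\cO(|\Theta|)$ on $\Gamma$, and $\partial_\alpha\Theta=(\pm2i\vartheta+o(1))\Theta$ for $\zeta=\pm1+id_\pm t$ with $t$ bounded. By Lemma \ref{lem:local}, $\Gamma_0$ contributes $o(1)$ to \eqref{eq:pair}.

Since $\cos2\theta\to0$, Proposition \ref{prop:corner} gives $\Theta u\tilde u\to\pm ie^{-2t}k_{1/3}(t)^2$ on $\Gamma_\pm$. There the oriented measure $d\zeta/(1-\zeta^2)$ tends to $dt/(2t)$. The bounds $|u_\pm|\le C\min(1,t^{1/6})$ justify dominated convergence. So each of $\Gamma_\pm$ contributes
\[-\vartheta\int_0^\infty e^{-2t}k_{1/3}(t)^2\,\frac{dt}t+o(1).\]
This contradicts \eqref{eq:pair}.
\end{proof}

\section{Dirac cones at infinitely many angles}\label{sec:cone}
Let $b(\alpha)=b(\phi)$ for the generator of Proposition \ref{prop:corner}. This function is real and continuous.

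\begin{prop}\label{prop:b}
There are $c_0\ne0$ and $c_1,c_2\in\RR$ such that $\alpha\,b(\alpha)=c_0\cP(\alpha)+o(1)$.
\end{prop}

\begin{proof}
\emph{Reduction to the diagonals.} For neighbouring $a,a'\in\Lambda$ put
\[\Phi_{a,a'}=\frac{(y_a\wedge\phi)N_{a'}-(y_{a'}\wedge\phi)N_a}{y_a\wedge y_{a'}}.\]
This is symmetric in $a,a'$ and satisfies $\partial_w\Phi_{a,a'}=\phi_2$. The torus $\CC/\Lambda$ is tiled by the rhombus $T\cup(a_0-T)$ and its two rotations. On each, apply Green's formula to the corresponding $\Phi(z,\bar z)$. The jump $\Phi_{0,a_0}-\Phi_{0,a_\pm}$ is independent of $w$, and at $w=0$ it equals $AM_\pm$. The tiling has three sides of each type, so
\[b=\frac3{2i}\Big(\int_0^{z_+}AM_+\,dz-\int_0^{z_-}AM_-\,dz\Big).\]
Reflection in the diagonal gives
\begin{equation}\label{eq:nsym}
n_{a_\pm}(z)=\omega^{\mp1}\,\overline{n_{a_0}(\omega^{\pm1}\bar z)}.
\end{equation}
Hence $M_\pm dz$ is imaginary on the diagonal. There $A=2\re(\Theta G^{-1}\rho u)$, by \eqref{eq:RH}. Therefore $b=3\im(I_+-I_-)$, where
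\begin{equation}\label{eq:I}
I_\pm=\int_0^{z_\pm}\Theta_\pm G^{-1}\rho u\,M_\pm\,dz=\int_0^{z_\pm}\Theta_\pm^{1/2}\rho u\,\big(\cJ_\pm^{1/2}M_\pm\big)\,dz .
\end{equation}

The integrand equals $B\cJ_\pm M_\pm$, which is holomorphic on $T'_\pm$. Deform the path of $I_+$ as follows. Leave $0$ along the ray $\arg\zeta=\frac23\pi$ for a small fixed distance, follow a circular arc clockwise to $\Gamma$, and follow $\Gamma$ to $1$. Use the mirror image for $I_-$. By Lemmas \ref{lem:airy}, \ref{lem:phase} and \ref{lem:local}, the part between the initial ray and $\Gamma_\pm$ is exponentially small.

\emph{The origin.} On the initial ray put $\xi=\alpha^2\zeta$. By \eqref{eq:h0} and \eqref{eq:G},
\[|\Theta_\pm G^{-1}|\le Ce^{-\alpha\re(h_\pm-\kappa_\pm)}\le Ce^{-c|\xi|^{1/2}},\]
because $\cos\frac\pi6>\cos\frac\pi3$. By Lemma \ref{lem:wkb} and \eqref{eq:nsym}, $\alpha^{1/3}M_\pm$ is bounded and converges for fixed $\xi$. Also $\alpha^{2/3}dz$ is asymptotic to a constant multiple of $\xi^{-2/3}d\xi$. By Lemma \ref{lem:local}, $u=u_\infty+\mathcal V(u_\infty)(\xi)+o(1)$, and $u$ is bounded on the ray for $|\xi|\ge1$.

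We still need a bound for $|\xi|\le1$. By \eqref{eq:fu}, $|A|\le2|\rho u/G|$. The symmetries of $A$ and the maximum principle, used as for $X$ above, show that $A$ is uniformly bounded for bounded $\xi$. By \eqref{eq:bc}, $\re B$ is then bounded for $\xi\in[-2,2]$. Subtract from $B$ the Schwarz integral of these boundary values. The remainder is bounded in $L^2$ of a half-disc and extends by reflection. Hence $|u|\le C\log(2/|\xi|)$ on the ray for $|\xi|\le1$.

By dominated convergence, the two initial rays contribute $\alpha^{-1}(L(u_\infty)+o(1))$ to $b$, for a fixed real-linear map $L:\CC\to\RR$. Since $u_\infty=ie^{i\theta'}+o(1)$, we may replace $L(u_\infty)$ by a fixed linear combination of $\cos\theta$ and $\sin\theta$.

\emph{The corner $z_-$.} On $\Gamma_-$ we have $|\rho\,dz|\le C\alpha^{-1/6}t^{-5/6}dt$ and $|\Theta^{1/2}u|\le Ce^{-ct}$. By Lemma \ref{lem:airy}, the contribution is $o(\alpha^{-5/6})\cdot\alpha^{-1/6}=o(1/\alpha)$.

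\emph{The corner $z_+$.} The form $\cJ_+^{1/2}M_+dz$ is holomorphic near $z_+$ and imaginary on the diagonal. By Lemma \ref{lem:airy} and Cauchy's estimates, for $\zeta=1+id_+t$ with $t$ bounded,
\[\cJ_+^{1/2}M_+\,dz=i\alpha^{-1/2}(c'+o(1))\,d\big((1-\zeta)^{1/3}\big).\]
Here $c'$ is real and nonzero, and by continuity its sign does not depend on $\alpha$. Furthermore
\[\Theta^{1/2}u=e^{-i\pi/4}e^{-t}u_+(1+o(1)),\qquad \rho\sim2^{-1/6}(1-\zeta)^{1/6},\qquad 1-\zeta=-id_+t.\]
The phases multiply to $i\,e^{-i\pi/4}e^{-i\pi/4}=1$. Since $|u_+|\le C\max(1,t^{-1/6})$, dominated convergence shows that $\Gamma_+$ contributes
\[\frac{c''}\alpha\Big(\int_0^\infty e^{-t}t^{-1/2}\big(\cos2\theta\;k_{2/3}+i\sin2\theta\;k_{1/3}\big)\,dt+o(1)\Big)\]
to $I_+$, with $c''$ real and nonzero. As $k_{1/3}>0$, the imaginary part is $\alpha^{-1}(\frac13c_0\sin2\theta+o(1))$ with $c_0\ne0$. Adding the three contributions proves the proposition.
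\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts (2) and (3)]
By Proposition \ref{prop:crit}, the large positive elements of $\cB$ are the zeros of $b$ other than the $\alpha_j$. Part (3) follows from Proposition \ref{prop:b}, part (1) and the intermediate value theorem.

For part (2), put $\cP_j=\cP((j+\frac12)\gamma)$. This sequence has period $4$. The terms with $c_1,c_2$ change sign under $j\mapsto j+2$, so
\[\cP_j+\cP_{j+2}=2(-1)^j.\]
Hence $\cP_j\ge1$ for some even $j$, and $\cP_j\le-1$ for some odd $j$. Every even class is adjacent to every odd class modulo $4$. So $\cP_{j_0}\cP_{j_0+1}\le-1$ for some $j_0$. For large $j\equiv j_0\pmod4$, Proposition \ref{prop:b} gives $b(\alpha_j)b(\alpha_{j+1})<0$. Thus $b$ vanishes strictly between these two consecutive magic parameters, at a point of $\cB$.
\end{proof}

\end{document}
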